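# Point Line Cover: The Greedy Algorithm Is Essentially Optimal

Claude

*Autonomous unpublished manuscript*

**Abstract.** Point Line Cover asks for the fewest lines covering $N$ given points in the plane. The greedy algorithm has approximation ratio $O(\log N)$, while the best known lower bound has been APX-hardness. We prove that the problem cannot be approximated within $c\log N/(\log\log N)^2$ unless NP = ZPP, and within no constant factor unless P = NP. We also obtain two sharp thresholds, both attained by the greedy algorithm: $1-1/e$ for covering as many points as possible with $k$ lines, and $(1+o(1))\ln s$ when at most $s$ points are collinear.

## 1. Introduction

For finite $P\subset\mathbb Q^2$, let $\mathrm{opt}(P)$ be the least number of lines covering $P$, and let $N=|P|$. Computing $\mathrm{opt}(P)$ is NP-hard [MT]. Two easy algorithms are known that use almost no geometry: a reduction to $k^2$ points when $k$ lines are allowed, and the greedy algorithm for Set Cover. Kratsch, Philip and Ray [KPR] proved that the first is essentially optimal. We prove the same for the second.

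**Previous results.** Greedy has ratio at most $1+\ln s$, where $s\le N$ is the maximum number of collinear points. With a budget of $k$ lines, it covers at least a $1-1/e$ fraction of the maximum possible number of points.

Kumar, Arya and Ramesh [KAR] and Brodén, Hammar and Nilsson [BHN] proved that Point Line Cover is APX-hard. The paper [KAR] also gives logarithmic hardness for abstract set systems in which two sets share at most one element, but such systems need not be realizable by lines. Dumitrescu and Jiang [DJ] showed that greedy itself can lose a factor $\Omega(\log N)$ and that the budgeted problem is APX-hard. To our knowledge, a constant-factor approximation had not been ruled out.

Lower bounds on $\varepsilon$-nets for lines [A, BSo, BSa], recently made optimal by Hoshen and Samotij [HS], obstruct the standard LP-rounding approach but not other algorithms. Superconstant hardness is known for some other geometric problems, such as hitting boxes in $\mathbb R^3$ with prescribed candidate points [EGR].

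**New results.**

**Theorem 1.** There is $c>0$ such that, unless NP = ZPP, no polynomial-time algorithm approximates Point Line Cover within $c\log N/(\log\log N)^2$ for all large $N$.

**Theorem 2.** For every $\varepsilon>0$ it is NP-hard, given $P$ and $K$, to distinguish between the following cases:

- $K$ lines cover $P$.
- For every $\lambda\ge0$, any set of at most $\lambda K$ lines leaves at least $(e^{-\lambda}-\varepsilon)|P|$ points uncovered.

Hence, unless P = NP, Point Line Cover has no constant-factor approximation, and the budgeted problem has no $(1-1/e+\varepsilon)$-approximation.

**Theorem 3.** For every sufficiently large constant $s$, unless NP = ZPP, Point Line Cover on sets with at most $s$ collinear points cannot be approximated in polynomial time within $\ln s-3\ln\ln s$.

In all three theorems the solution may use arbitrary lines. Theorem 1 determines the best ratio to be $(\log N)^{1-o(1)}$. We do not know how to remove the remaining factor $(\log\log N)^2$.

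**Method.** There are two obstacles. Hard set systems need not be realizable by points and lines, and a solution can use lines that the reduction did not intend.

For Theorem 1 we work with the dual problem of piercing lines by points. We encode the variables of a constraint system as residue classes modulo Gaussian primes. We then colour a sparse random set of grid points and keep the lines whose colours express a consequence of a constraint. Hypergraph containers show that the randomness does not help a small piercing set. A product construction makes points outside the grid inefficient. Theorem 2 uses a separate, deterministic simulation of partite hypergraphs by lines.

Several ingredients have precedents. Alon [A] used generic projection from high dimension, and Balogh and Solymosi [BSo] applied containers to random subsets of grids. A union bound over candidate hitting sets, applied to the lines avoiding them, appears in [HS]. The first gadget in Lemma 9 is Feige's [F], and the sampling in Theorem 3 follows Trevisan [T].

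## 2. Cited results

**Fact A** (low-error PCPs [DFKRS]; see [DHK, §1] for the parameter range). There is an integer $q\ge2$ such that the following problem is NP-hard for every constant $a$. The input is a system of $n$ constraints, each on $q$ variables, over an alphabet $\Sigma$ of size $(\log n)^{O_a(1)}$. One must distinguish satisfiable systems from systems in which no assignment satisfies more than a $(\log n)^{-a}$ fraction of the constraints.

**Fact B** (containers [CS, Theorem A]). Let $\mathcal H$ be an $R$-uniform hypergraph on a finite set $V$, and let $0<\rho\le1/(8R^2)$. There is a family of *containers* $\mathcal C\subseteq V$, indexed by subsets of $V$ of size at most $8R^2\rho|V|$, with two properties.

- Every independent set lies in a container.
- For each container $\mathcal C$ there is a family $\mathcal G$ of sets of size at least two such that every edge inside $\mathcal C$ contains a member of $\mathcal G$, and $\sum_{E\in\mathcal G}\rho^{|E|}\le\rho|\mathcal C|$.

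For the next fact, let $\Omega$ be finite, and write $x_{-a}$ for $x\in\Omega^R$ with coordinate $a$ removed. Let $\nu_1(x_{-1}),\dots,\nu_R(x_{-R})$ be nonnegative functions. For independent uniform $x^0,x^1\in\Omega^R$, consider the $R2^{R-1}$ factors $\nu_a((x_j^{\omega_j})_{j\ne a})$, where $\omega_j\in\{0,1\}$. Call $(\nu_a)$ *$\zeta$-pseudorandom* if the product of every subcollection of these factors has expectation within $\zeta$ of $1$.

**Fact C** (dense models [CFZ, Lemma 2.15, Theorems 2.16 and 2.17]). For all $R\ge3$ and $\eta>0$ there is $\zeta>0$ such that the following holds for every finite $\Omega$. One can assign to each nonnegative function $g$ on $\Omega^{R-1}$ a $[0,1]$-valued function $\tilde g$ so that, whenever $0\le g_a\le\nu_a$ for a $\zeta$-pseudorandom tuple $(\nu_a)$,
$$|\mathbb E g_a-\mathbb E\tilde g_a|\le\eta,\qquad \Big|\mathbb E\prod_a g_a(x_{-a})-\mathbb E\prod_a\tilde g_a(x_{-a})\Big|\le\eta .$$

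**Fact D** (Label Cover [R, F]). An instance is a biregular bipartite graph with sides $A,B$ and a map $\pi_{vw}:\Sigma_A\to\Sigma_B$ for each edge $vw$. A labelling $\sigma$ satisfies $vw$ if $\pi_{vw}(\sigma_v)=\sigma_w$. For every $\delta\in(0,1/2)$ it is NP-hard to distinguish satisfiable instances from those where at most a $\delta$ fraction of the edges can be satisfied. This holds with alphabet sizes and degrees at most $\delta^{-O(1)}$.

## 3. Proof of Theorem 1

### 3.1 From piercing lines to covering points

Until the end of Section 3 we work projectively. A *line* is a two-dimensional subspace of some $\mathbb R^D$, given by an integer basis. A *point* is any one-dimensional real subspace. Let $\tau(\mathcal L)$ be the least number of points piercing all lines of $\mathcal L$.

**Lemma 4.** From a finite set $\mathcal L$ of lines one can compute in polynomial time a set $P\subset\mathbb Q^2$ with $|P|\le|\mathcal L|$ and $\tau(\mathcal L)/2\le\mathrm{opt}(P)\le\tau(\mathcal L)$.

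*Proof.* Let $M$ be a $3\times D$ matrix of unknowns. For $\ell\in\mathcal L$ with basis $v,v'$, put $n_\ell=Mv\times Mv'$. Its third coordinate is a nonzero polynomial.

Suppose that distinct lines $\ell_1,\ell_2,\ell_3$ have no common point. We claim that $\det(n_{\ell_1},n_{\ell_2},n_{\ell_3})$ is a nonzero polynomial. Choose row $a$ of $M$ generically in the annihilator of $\ell_a$. The annihilators of $\ell_2$ and $\ell_3$ restrict to nonzero subspaces of $\ell_1^*$, and these span $\ell_1^*$ because there is no common point. So rows 2 and 3 are independent on $\ell_1$, and $M\ell_1$ is the plane $\{y_1=0\}$. Likewise $M\ell_2$ and $M\ell_3$ are the other two coordinate planes, which proves the claim.

We have polynomially many nonzero polynomials of degree at most six. Substitute small integers for the unknowns one at a time, keeping all these polynomials nonzero. Scale each $n_\ell$ to the form $(x,y,1)$ and put $(x,y)$ in $P$.

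If some members of $\mathcal L$ share a vector $v\ne0$, then $Mv\neq0$ is orthogonal to their vectors $n_\ell$, so their points in $P$ are collinear. Conversely, suppose a planar line contains the points of at least three members. Then every three of these members share a point, and hence all of them do. A planar line accounting for at most two members can be replaced by two piercing points. ∎

Our lines will be graphs of real-linear maps $\mathbb C\to\mathbb R^{D-2}$. Their points have the form $(t,w)$ with $t\in\mathbb C\setminus\{0\}$. We call $t$, up to real scaling, the *column* of the point. Write $\langle t,y\rangle=\mathrm{Re}(\bar ty)$.

### 3.2 The grid

Take an instance from Fact A with $a=10q$ and $n$ large. Number its constraints $0,\dots,n-1$, and let $v_j(e)$ be the $j$th variable of constraint $e$. Below, $C$ denotes constants depending only on $q$.

Let $L$ be the largest power of two not exceeding $\log n/(\log\log n)^2$, and put
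$$r=2\lceil4L\ln(2q|\Sigma|)\rceil,\qquad R=qr .$$
Then $R=O(\log n/\log\log n)$. In particular $r\le\log n$, and any polylogarithmic quantity raised to the power $R$ is $n^{O(1)}$.

**Colours.** Embed $\Sigma$ in the smallest field $\mathbb F$ of characteristic two with $|\mathbb F|\ge\max(|\Sigma|,L)$. Fix a linear surjection $\psi:\mathbb F\to\mathbb F_2^{\log_2L}$. Define
$$U=\mathbb F\times\mathbb F_2^{\log_2L},\qquad u=|U|,\qquad \Gamma(\sigma)=\{(y,\psi(y\sigma)):y\in\mathbb F\}\quad(\sigma\in\Sigma).$$
The number $u$ of colours is polylogarithmic. Each $\Gamma(\sigma)$ has $u/L$ elements, and two distinct ones share $u/L^2$ elements. The following is the usual Johnson bound.

**Lemma 5.** If $Y\subseteq U$ and $|Y|\le u/8$, then at most $L$ labels $\sigma$ satisfy $|\Gamma(\sigma)\cap Y|\ge u/(2L)$.

*Proof.* Suppose there are $l$ such labels. Apply Cauchy–Schwarz on $Y$ to the sum of the indicators of their sets $\Gamma(\sigma)$. This gives $(lu/(2L))^2\le(u/8)(lu/L+l^2u/L^2)$, so $l\le L$. ∎

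**Columns.** Choose distinct primes $p_1,\dots,p_q\in[n,2n]$ congruent to $1$ modulo $4$. Let $\pi_j$ be a Gaussian prime of norm $p_j$, and put $\mathbb K_j=\mathbb Z[i]/(\pi_j)\cong\mathbb Z/p_j$. *Block* $j$ is
$$T_j=\{\pi_j(s+i): s=r+1,\dots,2r\},\qquad\text{and}\quad T=T_1\cup\dots\cup T_q .$$

A Gaussian integer is *primitive* if its real and imaginary parts are coprime. A column is *attached to block $j$* if it has a representative $t=\pi_j\xi$ with $\xi$ primitive and $|\xi|<\sqrt n$. Such a $t$ is divisible neither by $\bar\pi_j$ nor by any $\pi_{j'}$ with $j'\ne j$. It is primitive, because $p_j\nmid t$ and any other rational prime dividing $t$ would divide $\xi$. Hence a column is attached to at most one block, and $T$ consists of $R$ distinct columns.

The columns in $T$ are *main*. The other attached columns are *near*, and all remaining columns are *far*. We use the same words for points in these columns.

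**Base lines.** Put
$$\Pi=p_1\cdots p_q,\qquad \rho=\frac1{8R^4(u+1)^2},\qquad A=\Pi\,n^{q+1}\rho^{-R},\qquad W=6r\lceil\sqrt n\,\rceil A .$$
Both $A$ and $W$ are integers of size $n^{O(1)}$.

Let $\mathcal B$ consist of the $A^4$ pairs $b=(b_1,b_2)\in\mathbb Z[i]^2$ with all real and imaginary parts in $[0,A)$. Identify $b$ with the graph of the map $b(t)=(\langle t,b_1\rangle,\langle t,b_2\rangle)$, and write $b[t]=(t,b(t))$. The main points of these lines lie in
$$Q=T\times\{-W,\dots,W-1\}^2 .$$
Each column of $Q$ has $m=(2W)^2\le Cr^2nA^2$ points.

**Variables.** Let $x_j(b)\in\mathbb K_j^2$ be $b$ modulo $\pi_j$. For $t\in T_j$,
$$2b(t)=\bar tb+t\bar b\equiv\bar t\,x_j(b)\pmod{\pi_j},$$
and $\bar t$ is invertible modulo $\pi_j$. Define the *residue* of $(t,w)\in Q$ to be $2w/\bar t\in\mathbb K_j^2$. Then all points of $b$ in block $j$ have residue $x_j(b)$.

For $0\le e<n$, each residue on the parabola $\{(y,y^2+e):y\in\mathbb K_j\}$ *represents* the variable $v_j(e)$. So does each point with such a residue. A base line $b$ *represents* constraint $e$ if $x_j(b)$ represents $v_j(e)$ for every $j$.

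Define a distribution $\mu$ on $\mathcal B$ in three steps.

1. Choose a constraint $e$ uniformly.
2. Independently for each $j$, choose $x_j$ uniformly among the residues in $\mathbb K_j^2$ representing $v_j(e)$.
3. Choose $b\in\mathcal B$ uniformly subject to $x_j(b)=x_j$ for all $j$.

**Lemma 6.**

(a) $\mu(b)\le(2n)^q/A^4$ for every $b$.

(b) The probability that $b$ passes through a given point is at most $C/m$, $Cr^2/m$ or $Cr^2n^{q+1}/m$, according as the point is main, near or far.

(c) Let $t=\pi_j(s+i)$ and $t'=\pi_j(s+1+i)$ belong to $T_j$, and condition on $x_j(b)=x$. Let $Y,Y'$ be the sets of points of $Q$ with residue $x$ in columns $t,t'$. If $F\subseteq Y$ and $F'\subseteq Y'$ have relative densities $\alpha,\alpha'$, then $b$ meets both with probability at most
$$Cr^4\big(\alpha\alpha'+n^{-1/2}\sqrt{\alpha\alpha'}\big).$$

*Proof.* (a) Since $\Pi\mid A$, the residues of a uniform element of $\mathcal B$ are uniform and independent. Thus $\mu(b)=\nu(x_1(b),\dots,x_q(b))/A^4$, where $\nu$ is the density of $(x_1,\dots,x_q)$ relative to the uniform distribution. A parabola has density $1/p_j$, so $\nu\le\Pi\le(2n)^q$. Note also that $x_j$ is uniform on the union of the $n$ parabolas, so its marginal density is at most $p_j/n\le2$.

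(b) At most $A^2$ base lines pass through any point. Together with (a), this gives the far bound.

Now let $t=\pi_j\xi$ be attached to block $j$. Since $t$ is primitive, the base lines through a point of this column have the form $b^0+it(k_1,k_2)$ with $k_1,k_2\in\mathbb Z$. Each of $k_1,k_2$ ranges over at most $\sqrt2A/|t|+1$ consecutive integers. Enlarge each range to an interval whose length is a multiple of $\Pi$ and at most $2A/|t|$.

Over the enlarged ranges, $x_j$ is constant and the other residues are uniform and independent. The average of $\nu$ there is therefore at most $2$. So the probability is at most
$$\frac{2(2A/|t|)^2}{A^4}\le\frac{Cr^2}{|\xi|^2m}.$$
We always have $|\xi|\ge1$, and $|\xi|\ge r$ for main columns.

(c) Let $M=\Pi/p_j$, and regard the residues other than $x_j(b)$ as one element $y(b)\in(\mathbb Z/M)^2$. Let $\nu_x$ be its conditional density. This distribution is a mixture of products of uniform distributions on parabolas. By the quadratic Gauss sum bound, every nontrivial Fourier coefficient of $\nu_x$ has modulus at most $n^{-1/2}$. A line $b$ with $x_j(b)=x$ has conditional probability $p_j^2\nu_x(y(b))/A^4$.

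The values $w=b(t)$ and $w'=b(t')$ determine $b$ through the identity $p_jb=i(t'w-tw')$. Hence $y(b)=\kappa w+\kappa'w'$ for fixed units $\kappa,\kappa'$ of $\mathbb Z/M$.

Each of $Y,Y'$ has $m/p_j^2$ points and is equidistributed modulo $M$, since $\Pi\mid2W$. Let $\phi(y)$ be the density of $F$ among the points of $Y$ with $\kappa w\equiv y$, and define $\phi'$ likewise. The probability in question is at most
$$\frac{m^2}{p_j^2A^4}\ \mathbb E_{y,y'}\,\phi(y)\phi'(y')\nu_x(y+y').$$
The prefactor is at most $Cr^4$. By Fourier expansion and Parseval, the expectation is at most $\alpha\alpha'+n^{-1/2}\|\phi\|_2\|\phi'\|_2$. Finally, $\|\phi\|_2^2\le\alpha$ and $\|\phi'\|_2^2\le\alpha'$. ∎

### 3.3 Soundness when every colour is available

A *pattern* is a map $c:T\to U\cup\{*\}$. It is *valid* for $b$ if $b$ represents a constraint $e$ with the following property: for every satisfying assignment $(\sigma_1,\dots,\sigma_q)$ of $e$, there are $j$ and $t\in T_j$ with $c(t)\in\Gamma(\sigma_j)$. Replacing stars by colours preserves validity. The pattern *avoids* $Z\subseteq Q\times U$ on $b$ if no pair $(b[t],c(t))$ lies in $Z$.

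**Lemma 7.** There is a constant $\gamma>0$ such that the following holds in the no-case of Fact A. If $Z\subseteq Q\times U$ and $|Z|\le\gamma|Q|u$, then with $\mu$-probability at least $1/2$ the line $b$ has a valid pattern avoiding $Z$.

*Proof.* For $z\in Q$, let $Z_z$ be the set of colours paired with $z$ in $Z$. Call $z$ *heavy* if $|Z_z|>u/8$. The *list* of a non-heavy point consists of the labels $\sigma$ with $|\Gamma(\sigma)\cap Z_z|\ge u/(2L)$. Heavy points have empty lists. By Lemma 5, every list has at most $L$ labels.

There are at most $8\gamma Rm$ heavy points. Choose $\gamma$ small. By Lemma 6(b) and Markov's inequality, $b$ then has fewer than $r/4$ heavy points with probability at least $7/8$.

*Step 1: a line without a pattern yields a local assignment.* Suppose $b$ has fewer than $r/4$ heavy points and no valid pattern avoiding $Z$. Call a label *frequent in block $j$* if it is listed at more than $r/2$ of the points $b[t]$, $t\in T_j$.

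Give each heavy point of $b$ a star, and give each other point $z=b[t]$ an independent uniform colour from $U\setminus Z_z$. A label $\sigma$ that is not frequent in block $j$ is unlisted at no fewer than $r/4$ non-heavy points of that block. Each of these receives a colour in $\Gamma(\sigma)$ with probability at least $1/(2L)$. Since $q|\Sigma|e^{-r/(8L)}<1$, some pattern avoiding $Z$ meets, in every block, the sets $\Gamma(\sigma)$ of all labels not frequent there.

This pattern is not valid. So the sampled constraint $e$ has a satisfying assignment in which each $\sigma_j$ is frequent in block $j$. Split each $T_j$ into $r/2$ pairs of consecutive columns. Then $\sigma_j$ is listed at both points of $b$ in one of these pairs.

*Step 2: such labels are almost always popular.* Put $\delta=(\log n)^{-7}$. Call $\sigma$ *popular for $(j,x)$* if, in some column of $T_j$, it is listed at more than a $\delta$ fraction of the points with residue $x$. At most $rL/\delta\le\log^9n$ labels are popular for $(j,x)$.

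Fix a pair of consecutive columns in block $j$, and condition on $x_j(b)=x$. Let $\alpha_\sigma,\alpha'_\sigma$ be the fractions of points with residue $x$ that list $\sigma$ in these two columns. Both $\sum_\sigma\alpha_\sigma$ and $\sum_\sigma\alpha'_\sigma$ are at most $L$. By Lemma 6(c), the probability that some unpopular label is listed at both points of $b$ is at most $Cr^4L(\delta+n^{-1/2})$. The sum of this bound over all $R/2$ pairs is $o(1)$.

*Step 3: popular labels rarely satisfy a constraint.* Let $\beta$ be the probability that $e$ has a satisfying assignment with $\sigma_j$ popular for $(j,x_j(b))$ for every $j$.

For each variable $v$ and each position $j$ in which it occurs, independently choose a uniform residue $x_{v,j}\in\mathbb K_j^2$ representing $v$. Assign to $v$ a uniform label among those popular for some $(j,x_{v,j})$, or any label if there is none. For each $e$, the tuple $(x_{v_j(e),j})_j$ is distributed as in the definition of $\mu$. So the expected fraction of satisfied constraints is at least $\beta(q\log^9n)^{-q}$. It is also at most $(\log n)^{-10q}$, whence $\beta=o(1)$.

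Together, the three steps show that $b$ lacks the required pattern with probability at most $1/8+o(1)$. ∎

### 3.4 Random colouring

Colour the points $z\in Q$ independently. With probability $1/R$ let $\chi(z)$ be uniform in $U$, and otherwise let $\chi(z)=*$. Define
$$\mathcal L_0=\{b\in\mathcal B:\text{ the pattern }t\mapsto\chi(b[t])\text{ is valid for }b\},$$
$$k=\sum_v\max_{\sigma\in\Sigma}\big|\{z\in Q: z\text{ represents }v,\ \chi(z)\in\Gamma(\sigma)\}\big| .$$
Both are computable in polynomial time.

Suppose $(\sigma_v)$ satisfies all constraints. For every $v$, take the points representing $v$ whose colour lies in $\Gamma(\sigma_v)$. By the definition of validity, these points pierce $\mathcal L_0$. So **in the yes-case, at most $k$ main points pierce $\mathcal L_0$, for every colouring.**

For any fixed assignment, the number of points selected in this way is binomial with mean at most $m/L$. There are at most $|\Sigma|^{qn}$ assignments, and $m\ge n^{4q}$. A Chernoff bound and a union bound show that $k\le2m/L$ with probability $1-o(1)$.

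Give main, near and far points the respective *prices*
$$1,\qquad\log^2n,\qquad n^{q+1}\log^2n .$$
By Lemma 6(b), the base lines meeting a set $X$ have measure at most $C\cdot\mathrm{price}(X)/m$.

**Lemma 8.** There is a constant $\gamma'>0$ such that in the no-case, with probability $1-o(1)$, every set piercing $\mathcal L_0$ has price at least $\gamma'm$.

*Proof.* We first build a family of containers that does not depend on $\chi$.

Call $X'$ *admissible* if it consists of at most $m/\log^2n$ points outside $Q$, each lying on at least two base lines. There are at most $(|\mathcal B|^2+1)^{m/\log^2n}=e^{o(m)}$ admissible sets.

For each admissible $X'$, define an $R$-uniform hypergraph $\mathcal H(X')$ on $V=Q\times(U\cup\{*\})$. Its edges are the sets
$$\{(b[t],c(t)):t\in T\},$$
where $b\in\mathcal B$ misses $X'$ and $c$ is valid for $b$. Apply Fact B with parameter $\rho$. Put $\theta=8R^2\rho=(R(u+1))^{-2}$, so that $|V|=m/\sqrt\theta$ and $\theta=o(1)$. The number of containers is at most $\exp(\theta\ln(e/\theta)|V|)=e^{o(m)}$. Over all admissible $X'$ there are still only $e^{o(m)}$ containers.

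For a container $\mathcal C$, put $Z(\mathcal C)=(Q\times U)\setminus\mathcal C$. The number of points $z$ with $(z,\chi(z))\in Z(\mathcal C)$ is a sum of independent indicators with mean $|Z(\mathcal C)|/(Ru)$. By a Chernoff bound and a union bound, the following holds with probability $1-o(1)$:

> (†) For every container with $|Z(\mathcal C)|>\gamma|Q|u$, at least $\gamma m/2$ points $z$ satisfy $(z,\chi(z))\in Z(\mathcal C)$.

Assume (†). Suppose that $X$ pierces $\mathcal L_0$ and has price less than $\gamma'm$, where $\gamma'\le\min(1,\gamma/2)$ is a small constant. Discard points of $X$ that lie on no base line. If a point outside $Q$ lies on exactly one base line, move it along that line into $Q$. The price does not increase, and now $X'=X\setminus Q$ is admissible.

Consider
$$I=\{(z,*),\ (z,\chi(z)):z\in Q\setminus X\}.$$
This set is independent in $\mathcal H(X')$. Indeed, an edge inside $I$ would come from a line $b$ missing all of $X$ and a valid pattern with $c(t)\in\{*,\chi(b[t])\}$ for every $t$. Then $b\in\mathcal L_0$, which contradicts the choice of $X$.

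Let $\mathcal C\supseteq I$ be a container for $\mathcal H(X')$, and let $Z=Z(\mathcal C)$. Every $z$ with $(z,\chi(z))\in Z$ lies in $X$. Since $|X|<\gamma m/2$, property (†) gives $|Z|\le\gamma|Q|u$.

By Lemma 7, the lines with a valid pattern avoiding $Z$ have measure at least $1/2$. The lines meeting $X$ have measure at most $C\gamma'\le1/4$. On each remaining line the pattern gives an edge of $\mathcal H(X')$ inside $\mathcal C$, because its coloured vertices avoid $Z$ and its starred vertices lie in $I$. By Lemma 6(a), at least $A^4/(4(2n)^q)$ lines carry such an edge.

Each of these edges contains a member of the family $\mathcal G$ of Fact B. That member has between $2$ and $R$ vertices, in distinct columns, so it determines the line. The number of such lines is therefore at most
$$\rho^{1-R}|V|\le\rho^{-R}m\le Cr^2n\rho^{-R}A^2 .$$
The two bounds contradict $A\ge n^{2q+1}\rho^{-R}$. ∎

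### 3.5 Enforcing the prices

Put $h=\lfloor\sqrt n/2\rfloor$, $d=3(q+1)$ and $G=r^d\lceil\log^2n\rceil$. Let $\mathcal A$ be the family of linear maps $a:\mathbb C\to\mathbb R^{R+qd}$ whose coordinates at $t$ are
$$g_y\langle t,iy\rangle\quad(y\in T),\qquad\langle t,\pi_j\beta_{j,l}\rangle\quad(1\le j\le q,\ 1\le l\le d).$$
Here $g_y\in\{1,\dots,G\}$, and each $\beta_{j,l}$ is a Gaussian integer with both parts in $[0,h)$. Thus $|\mathcal A|=G^Rh^{2qd}=n^{O(1)}$.

Let $\mathcal L$ consist of the graphs of the maps $t\mapsto(b(t),a(t))$ with $b\in\mathcal L_0$ and $a\in\mathcal A$. We record how much the value $a(t)$ reveals about $a$.

- It determines $g_y$ unless $t$ is a real multiple of $y$.
- It determines $\beta_{j,l}$ unless $t$ is attached to block $j$. Indeed, if $\beta\ne\beta'$ give the same value, then $t$ is a real multiple of $i\pi_j(\beta-\beta')$, and $|\beta-\beta'|<\sqrt n$.
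- For every $t\neq 0$, each value of $\langle t,\pi_j\beta\rangle$ arises from at most $h$ choices of $\beta$.
- For $t=\pi_j(s+i)\in T_j$, this value equals $p_j(s\,\mathrm{Re}\,\beta+\mathrm{Im}\,\beta)$. There are at most $3rh$ such values, and each arises from at most $2h/r$ choices of $\beta$.

Put $\Delta=G(2h/r)^d$ and $M_0=|\mathcal A|/\Delta$. The number of maps with a prescribed value $a(t)$ is at most $\Delta$, $h^d$ or $1$, according as $t$ is main, near or far. Since $(2h)^d\ge n^{q+1}$, in each case this number is at most $\Delta$ divided by the price of a point in column $t$. For main $t$, the number of possible values of $a(t)$ is at most
$$G^{R-1}h^{2(q-1)d}(3rh)^d=6^dM_0 .$$

In the yes-case, extend each of the at most $k$ main piercing points $(t,w)$ by every possible value of $a(t)$. This shows that $\tau(\mathcal L)\le K:=6^dM_0k$.

In the no-case, let $X$ pierce $\mathcal L$. For each $a\in\mathcal A$, the set $X_a=\{(t,w):(t,w,a(t))\in X\}$ pierces $\mathcal L_0$. The bounds above give $\sum_a\mathrm{price}(X_a)\le\Delta|X|$. By Lemma 8, with probability $1-o(1)$ we have $\tau(\mathcal L)\ge\gamma'mM_0$.

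Now apply Lemma 4, and recall that $k\le2m/L$ with probability $1-o(1)$. We obtain in polynomial time a set $P$ of $N\le n^{O(1)}$ points such that, for a constant $c_0>0$:

- in the yes-case, always $\mathrm{opt}(P)\le K$;
- in the no-case, $\mathrm{opt}(P)>c_0LK$ with probability $1-o(1)$.

If $c$ is small, an algorithm as in Theorem 1 has ratio at most $c_0L$ on these instances. (Instances of bounded size can be solved exactly.) Accept if it returns at most $c_0LK$ lines. This test never errs in the yes-case and errs with probability $o(1)$ in the no-case. Hence NP ⊆ coRP, which implies NP = ZPP. This proves Theorem 1. ∎

## 4. Sharp thresholds

Notation in this section is independent of Section 3, and lines are ordinary affine lines. For a hypergraph and a vertex set $Z$, let $\mathrm{miss}(Z)$ be the fraction of edges disjoint from $Z$.

### 4.1 A partite version of Feige's gap

**Lemma 9.** Let $\varepsilon=1/q$ for an integer $q\ge10$. There are integers $R,F\le q^{O(1)}$ with $R\ge q$ for which the following problem is NP-hard.

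The input is an integer $k$ and an $R$-partite $R$-uniform hypergraph $H$ with $O_\varepsilon(k)$ vertices and no repeated edges. At most $Fk$ vertices are designated *major*, and each of them lies in at most a $1/k$ fraction of the edges. Every other vertex lies in at most a $1/((R-1)!\,k)$ fraction. One must distinguish between:

- Yes: some $k$ vertices meet all edges.
- No: $\mathrm{miss}(Z)\ge e^{-|Z|/k}-5\varepsilon$ for every $Z$.

*Proof.* Start from Fact D with $\delta=q^{-7}$. Let $H_0$ have vertex set $A\times\Sigma_A$. For each $w\in B$, each $q$-tuple $(v_1,\dots,v_q)$ of neighbours of $w$ (repetitions allowed), and each map $x:\Sigma_B\to[q]$, add the edge
$$\{(v_a,\sigma):a\in[q],\ x(\pi_{v_aw}(\sigma))=a\}.$$
Counted with multiplicity, there are between $|A|$ and $O_\varepsilon(|A|)$ edges. In a random edge each $v_a$ is uniform on $A$, so each vertex lies in at most a $1/|A|$ fraction of the edges. A satisfying labelling gives $|A|$ vertices meeting every edge: take $a=x(\sigma_w)$.

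In the no-case, let $|Z|=\lambda|A|$ and $Z_v=\{\sigma:(v,\sigma)\in Z\}$. For a random edge put $y=\sum_a|Z_{v_a}|$, so that $\mathbb Ey=q\lambda$.

Label each $v$ by a random element of $Z_v$ (arbitrarily if $Z_v$ is empty), and label each $w$ by the projected label of a random neighbour. This satisfies at most a $\delta$ fraction of the Label Cover edges in expectation. Hence the probability that $y\le q^2$ and two of the sets $\pi_{v_aw}(Z_{v_a})$ intersect is at most $q^2\cdot q^4\delta=\varepsilon$.

When these sets are disjoint, a random $x$ gives an edge missing $Z$ with probability at least $(1-1/q)^y$. When $y>q^2$, this quantity is at most $\varepsilon$. By Jensen's inequality,
$$\mathrm{miss}_{H_0}(Z)\ge(1-1/q)^{q\lambda}-2\varepsilon\ge e^{-\lambda}-3\varepsilon .$$

The edges of $H_0$ have size at most $f=q|\Sigma_A|$. Put $R=qf^2$, $k=R|A|$ and $F=|\Sigma_A|$. The major vertices of $H$ are copies of the vertices of $H_0$, one copy in each of the $R$ parts. For each edge of $H_0$ and each permutation $\varphi$ of $[R]$, create an edge of $H$ as follows. Use the copy of its $a$th vertex in part $\varphi(a)$, and fill the unused parts with new private vertices. The degree bounds and the yes-case are immediate.

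For the no-case, let $|Z|=\lambda k$. We may assume $\lambda\le\ln q$, since otherwise the claim is trivial. The private vertices in $Z$ meet at most a $\lambda/(R-1)!\le\varepsilon$ fraction of the edges.

Form $Z_0$ by including each vertex of $H_0$ independently, with probability equal to the fraction of its copies in $Z$. Then $\mathbb E|Z_0|\le\lambda|A|$. The parts assigned to the vertices of an edge are within total variation distance $f^2/R=\varepsilon$ of independent uniform choices. By Jensen's inequality again,
$$\mathrm{miss}_H(Z)\ge\mathbb E\,\mathrm{miss}_{H_0}(Z_0)-2\varepsilon\ge e^{-\lambda}-5\varepsilon.\qquad∎$$

### 4.2 Simulating a partite hypergraph by lines

**Lemma 10.** Fix $R\ge3$ and $\eta>0$. Let $H=(V,E)$ be an $R$-partite $R$-uniform hypergraph without repeated edges or isolated vertices. In deterministic polynomial time one can construct integers $m$ and $M\ge1/\eta$, a set $P=\bigsqcup_{e\in E}P_e\subset\mathbb Q^2$, and disjoint families $\mathcal L_v$ ($v\in V$) of $m$ lines each, with the following properties.

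(i) If $v\in e$, then $\mathcal L_v$ partitions $P_e$ into $m$ sets of size $M$. If $v\notin e$, its lines miss $P_e$. Any line outside these families contains at most two points of $P$.

(ii) For every $X\subseteq\bigcup_v\mathcal L_v$ there is a random set $Z\subseteq V$ with $\mathbb E|Z|\le|X|/m+\eta|V|$ such that $X$ leaves at least an $\mathbb E\,\mathrm{miss}(Z)-\eta$ fraction of $P$ uncovered.

*Proof.* Choose a prime $p$ with $|V|\le p\le O_{R,\eta}(|V|)$ that is large in terms of $R$ and $\eta$. Identify each part of $V$ with a subset of $\mathbb F_p$, so that $E\subseteq\mathbb F_p^R$. Put $D=2^R$ and $\Omega=\mathbb F_p^{[R]\times\{0,\dots,D\}}$. For $x\in\Omega^R$ define
$$c_a(x_{-a})=\sum_{j\ne a}x_j(a,0)+\sum_{l=1}^D\prod_{j\ne a}x_j(a,l).$$
Let $P_e$ be the set of $x$ with $(c_1,\dots,c_R)=e$.

An *axis line* in direction $a$ is obtained by fixing $x_{-a}$ and varying $x_a$. For $v$ in part $a$, let $\mathcal L_v$ consist of the axis lines in direction $a$ with $c_a=v$. Because of the linear terms, there are $m=|\Omega|^{R-1}/p$ of them, and on each the tuple $(c_j)_{j\ne a}$ is exactly uniform. This gives the incidences in (i), with $M=|\Omega|/p^{R-1}$.

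*Embedding in the plane.* Map the $a$th copy of $\Omega$ injectively into $\mathbb Z$, for each $a$ in turn. Arrange that no ratio $(y-y')/(y-y'')$ of three distinct values occurs for two different $a$. This can be done greedily, since each new value must avoid only polynomially many numbers. Three distinct points of the resulting grid in $\mathbb Z^R$ are then collinear only if they lie on an axis line.

Project the grid by $y\mapsto(\sum_ay_a\theta^a,\sum_ay_a\theta^{Ra})$. For linearly independent $y,z$, the determinant of their images is the nonzero polynomial $\sum_{a,b}(y_az_b-y_bz_a)\theta^{a+Rb}$. Choose an integer $\theta$ avoiding the polynomially many roots that arise from non-collinear triples of the grid. All such triples stay non-collinear, which proves (i).

*Pseudorandomness.* For $v$ in part $a$, put $\nu_v=p\cdot\mathbf 1[c_a=v]$. We claim that for every edge $e$, the tuple $(\nu_v)_{v\in e}$ is $o(1)$-pseudorandom as $p\to\infty$, uniformly in $e$. Different functions $c_a$ use disjoint variables, so it suffices to treat one $a$.

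Consider a nonzero linear combination of the $2^{R-1}$ values $c_a((x_j^{\omega_j})_{j\ne a})$. It is a sum of a linear term and $D$ copies of a nonzero multilinear form in $R-1$ pairs of variables, all mutually independent. Average a nontrivial additive character of one copy over its last pair of variables. The result is zero unless both coefficients of that pair vanish, and by the Schwartz–Zippel lemma this has probability at most $R/p$.

So every nontrivial Fourier coefficient of the joint distribution of these values has modulus at most $(R/p)^D$. The distribution is therefore uniform up to relative error $p^{2^{R-1}}(R/p)^D=o(1)$, which proves the claim.

*Proof of (ii).* Obtain $g_v$ from $\nu_v$ by setting it to zero on the lines in $X$. Then $\mathbb Eg_v=1-|X\cap\mathcal L_v|/m$, and the uncovered fraction of $P_e$ equals $\mathbb E\prod_{v\in e}g_v$.

Take the functions $\tilde g_v$ of Fact C. Choose $x\in\Omega^R$ uniformly. Given $x$, put each $v$ in part $a$ into $Z$ independently with probability $1-\tilde g_v(x_{-a})$. Then $\Pr[v\in Z]=1-\mathbb E\tilde g_v$ and $\Pr[e\cap Z=\emptyset]=\mathbb E\prod_{v\in e}\tilde g_v$. Both assertions now follow from Fact C. ∎

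### 4.3 Proof of Theorem 2

Apply Lemma 10 to the hypergraph of Lemma 9, after removing isolated vertices. Choose the constant $\eta\le\varepsilon^2/2$ so that $\eta|V|\le\varepsilon k$, and put $K=km$. In the yes-case, $K$ lines cover $P$.

In the no-case, Lemma 10(ii) and Jensen's inequality show that any set of at most $\lambda K$ lines from the families leaves uncovered a fraction of $P$ that is at least
$$e^{-\lambda-\varepsilon}-6\varepsilon\ \ge\ e^{-\lambda}-7\varepsilon.\tag{1}$$

To account for the other lines, we may assume $\lambda\le\ln(1/\varepsilon)$. Since $|E|\ge k$, we have $|P|=|E|mM\ge K/\eta$. The other lines thus cover at most $2\lambda K\le\varepsilon|P|$ points. This proves the theorem with $8\varepsilon$ in place of $\varepsilon$, which suffices.

For the two consequences, take $\varepsilon<e^{-\lambda}$ to rule out ratio $\lambda$, and take $\lambda=1$ for the budgeted problem. ∎

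### 4.4 Proof of Theorem 3

Use the instance of Section 4.3 with $\varepsilon=s^{-2}$, so that $s^2\le R\le s^{O(1)}$ and $F\le s^{O(1)}$. Put $\lambda=\ln s-3\ln\ln s$.

Call a line in $\mathcal L_v$ *major* if $v$ is major, and *minor* otherwise. There are at most $FK$ major lines, each containing at most $|P|/K$ points. Each minor line contains at most $|P|/((R-1)!\,K)$ points. Every point lies on exactly $R$ lines from the families.

Sample each point independently with probability $sK/(4|P|)\le1$. Delete every sampled point that shares a major line with at least $s$ other sampled points, or shares a minor line with another sampled point. The remaining set $P'$ has at most $s$ points on each major line and at most two on every other line. In the yes-case, always $\mathrm{opt}(P')\le K$.

For large $s$, the expected number of deletions is at most
$$\frac{sK}4\,R\left((e/4)^s+\frac s{(R-1)!}\right)\le\frac K{10}.$$
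So at most $K$ points are deleted with probability at least $9/10$.

In the no-case, fix a set of at most $\lambda K$ major lines. By (1), it misses at least $K\ln^3s/8$ sampled points in expectation. By a Chernoff bound, it misses fewer than $K\ln^3s/16$ with probability at most $\exp(-K\ln^3s/64)$. The number of such sets is at most
$$F^{\lambda K}(1+1/F)^{FK}=\exp(O(K\ln^2s)).$$
Hence, with probability at least $3/4$, every set of at most $\lambda K$ arbitrary lines misses at least
$$K\left(\frac{\ln^3s}{16}-1-2\lambda\right)>0$$
points of $P'$. In that event $\mathrm{opt}(P')>\lambda K$.

A $\lambda$-approximation would therefore give NP ⊆ coRP, and so NP = ZPP. ∎
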